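\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\varepsilon}

\title[A weighted $L^3$ estimate and Carleson's problem]{A weighted $L^3$ estimate for convex curves and Carleson's problem on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that solutions of periodic dispersive equations of order $1<\alpha\le 3/2$ converge almost everywhere to their data in $H^s$ when $s>1/4$, which is the optimal threshold. We also obtain the sharp $L^p$ bound, up to the endpoint regularity, for the Schr\"odinger maximal function on the line for all $p\ge3$. Both follow from a sharp weighted $L^3$ extension estimate for convex plane curves.
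\end{abstract}

\maketitle

\section{Introduction}

This paper is about the pointwise behaviour of waves on the circle $\T=\R/\Z$ whose time frequencies form a convex sequence. The model is the Schr\"odinger equation on the line. Carleson \cite{Ca} proved that solutions with data in $H^s(\R)$ converge almost everywhere to the data when $s\ge1/4$, and Dahlberg and Kenig \cite{DK} showed that this fails for $s<1/4$. On the circle a wave returns to each point many times, and the threshold is harder to find. We consider the following equations.

\begin{definition}
Let $1<\alpha\le2$. A function $\varphi:\R\to\R$ is a \emph{dispersion relation of order $\alpha$} if, for large $|\xi|$, it is $C^2$ and $|\varphi''(\xi)|\sim|\xi|^{\alpha-2}$. The solution with data $f$ is
\[u(x,t)=\sum_{n\in\Z}\hat f(n)\,e(nx-\varphi(n)t),\]
where the series is summed in dyadic blocks.
\end{definition}

Examples are $\varphi(\xi)=|\xi|^\alpha$ and the gravity-capillary relation $\sqrt{(\xi+\xi^3)\tanh\xi}$, which has order $3/2$. For $\varphi(\xi)=\xi^2$, Moyua and Vega \cite{MV} proved convergence for $s>1/3$. The conjectured threshold is $1/4$; see \cite{De} for progress on the level sets, and \cite{CGZ,GT} for the recent solution on $\T^d$, $d\ge2$. For $\alpha<2$, decoupling \cite{BD} again gives $s>1/3$, and van der Corput's second derivative test gives $s>\alpha/4$. Neither reaches $1/4$ for any $\alpha>1$. Our first result does.

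\begin{theorem}\label{thm:conv}
Let $\varphi$ be a dispersion relation of order $\alpha$. If $s>\max(1/4,\alpha/6)$ and $f\in H^s(\T)$, then $u(x,t)\to f(x)$ as $t\downarrow0$ for almost every $x$. If $s<1/4$, this fails for some $f\in H^s(\T)$. In particular the threshold is $1/4$ for $1<\alpha\le3/2$.
\end{theorem}

The convergence comes from a maximal inequality.

\begin{theorem}\label{thm:max}
Let $\psi\in C^2([1,2])$ with $|\psi'|\lesssim1$ and $\psi''\sim1$, and let $N\le R\le N^2$. For every $\e>0$,
\[\Big\|\sup_{0\le t\le R}\Big|\sum_{N\le n\le 2N}c_ne\big(nx-\psi(n/N)t\big)\Big|\Big\|_{L^3(\T)}\lesssim_\e N^\e\big(N^{1/4}+R^{1/6}\big)\|c\|_{\ell^2}.\]
\end{theorem}

Both terms are needed (Section \ref{sec:ex}). When $\psi'\sim1$, the numbers $\psi(n/N)$ form, up to constants, a generalized Dirichlet sequence in the sense of Fu, Guth and Maldague \cite{FGM}. Fu, Ren and Wang \cite{FRW} showed that for such sequences the bound $N^{1/3}$ is sharp at $R=N^2$. Theorem \ref{thm:max} finds the sharp bound for every $R$ between $N$ and $N^2$.

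As in \cite{FGM}, only the convexity of the sequence is used. The sum is read as a superposition of planar wave packets. It is then estimated by refined decoupling and a count of packets, with a high-low decomposition to remove the exceptional ones. The count that we need leads to the following planar estimate.

\begin{theorem}\label{thm:weighted}
Let $\psi$ be as above and $Ef(x,t)=\int_1^2f(\xi)e(x\xi-t\psi(\xi))\,d\xi$. Let $\mu$ be a Borel measure on $\R^2$ with $\mu(P)\le|P|^{1/2}$ for every rectangle $P$ whose sides are at least $1$. Then for every $\e>0$ and $R\ge1$,
\[\|Ef\|_{L^3(B_R,\mu)}\lesssim_\e R^\e\|f\|_{2}.\]
\end{theorem}

The exponent $3$ cannot be lowered. To see this, let $Ef$ be a single wave packet and let $\mu$ be $R^{-3/4}$ times Lebesgue measure on its $R^{1/2}\times R$ tube. Then $\int|Ef|^pd\mu\sim R^{(3-p)/4}\|f\|_2^p$.

Refined decoupling was combined with Furstenberg-type inequalities by Wang and Wu \cite{WW}. The closest earlier work is that of Wu \cite{Wu}, who used this combination to prove a broad weighted $L^2$ estimate for one-dimensional weights, with a larger exponent than the one behind Theorem \ref{thm:weighted}. Our proof depends on the dimension $d$ of $\mu$ at large scales. After the heavy wave packets are removed, we pass to smaller squares if $d<3/2$ and use refined decoupling if $d\ge3/2$. At a typical point the directions of the heavy packets lie in few arcs. The main new observation (Lemma \ref{lem:narrow}) is that summing over $\ell$ arcs costs only $\ell^{2/3}$ in place of the $\ell$ given by Cauchy--Schwarz. This is exactly enough for the induction to close.

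\subsection{$L^p$ estimates for the Schr\"odinger maximal function on the line}

Theorem \ref{thm:weighted} also settles, up to the endpoint regularity, the following problem, for which we refer to Lee, Rogers and Seeger \cite{LRS}.

\begin{theorem}\label{thm:line}
If $3\le p<\infty$ and $s>1-2/p$, then
\[\Big\|\sup_{0\le t\le1}|e^{it\Delta}f|\Big\|_{L^p(\R)}\lesssim\|f\|_{L^p_s(\R)}.\]
\end{theorem}

The condition $s\ge1-2/p$ is necessary already at a fixed time. A bump of width $1$ and frequency $N$ shows that $s\ge1/p$ is necessary too, so the range $p\ge3$ is optimal. The range $p>4$ is in Rogers and Seeger \cite{RS}, and the best range known to us is $p\ge18/5$ \cite{Wu}.

For $\varphi(\xi)=\xi^2$, Theorem \ref{thm:conv} only recovers \cite{MV}. We do not determine the threshold for $|\xi|^\alpha$ when $\alpha>3/2$, and we do not treat endpoints.

Section \ref{sec:wp} sets up wave packets and rescaling. Sections \ref{sec:inc} and \ref{sec:hl} contain three incidence lemmas. Section \ref{sec:main} reduces Theorem \ref{thm:weighted} to an inductive proposition, which is proved in Section \ref{sec:proof}. The maximal estimates and the examples are in Section \ref{sec:max}.

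\medskip\noindent{\bf Notation.} We write $e(x)=e^{2\pi ix}$. The relation $X\lesssim Y$ means $X\le CY$, and $X\lessapprox Y$ means $X\lesssim_\e R^\e Y$ for every $\e>0$. Points of the plane are $z=(x,t)$, and $\pi_\sigma(z)=x-\sigma t$. The line $\pi_\sigma=b$ is said to have slope $\sigma$.

\section{Wave packets and rescaling}\label{sec:wp}

\subsection{General set-up}
Fix $\Lambda\ge1$, and let $\psi\in C^2(\R)$ satisfy $\Lambda^{-1}\le\psi''\le\Lambda$. Constants may depend on $\Lambda$ and on the parameter $A$ below, but not otherwise on $\psi$. An \emph{arc} is a dyadic interval $\tau=[\sigma_\tau,\sigma_\tau+|\tau|)\subset[0,1)$, regarded as a set of slopes. Define $\xi_\tau$ by $\psi'(\xi_\tau)=\sigma_\tau$. From now on $R$ is a power of $4$, and $\theta$ denotes an arc of length $R^{-1/2}$.

\begin{definition}
An \emph{$(R,A)$-family} is a collection of functions $F_\theta\in L^2(\R^2)$ with $\widehat{F_\theta}$ supported in the box
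\[|\xi_1-\xi_\theta|\le AR^{-1/2},\qquad|\xi_2+\psi(\xi_\theta)+\sigma_\theta(\xi_1-\xi_\theta)|\le AR^{-1}.\]
We write $F_\tau=\sum_{\theta\subset\tau}F_\theta$ and $F=F_{[0,1)}$. The \emph{energy} of $F_\tau$ is $\E(F_\tau)=R^{-1}\sum_{\theta\subset\tau}\|F_\theta\|_2^2$.
\end{definition}

The boxes have bounded overlap and total area $O(1/R)$. This and the locally constant property give
\begin{equation}\label{eq:loc}
\|F\|_\infty^2\lesssim\E(F),\qquad|F_\theta|^2\lesssim|F_\theta|^2*W_\theta,
\end{equation}
where $W_\theta(z)=R^{-3/2}(1+|\pi_{\sigma_\theta}z|/R^{1/2}+|t|/R)^{-100}$.

For a square $B$ of side $r$, let $\phi_B$ be a Schwartz function adapted to $B$, with $|\phi_B|\ge1$ on $B$ and Fourier support in the ball of radius $1/r$.

\begin{lemma}\label{lem:local}
Let $R^{1/2}\le r\le R$, and let $R_0$ be the least power of $4$ with $R_0\ge r$. The functions $\phi_BF_{\theta'}$, $|\theta'|=R_0^{-1/2}$, form an $(R_0,A')$-family with $A'=A'(A,\Lambda)$ and energy $\lesssim r^{-1}\sum_\theta\|\phi_BF_\theta\|_2^2$.
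\end{lemma}

\begin{proof}
The support condition follows from Taylor's formula. Since $1/r\le R^{-1/2}$, the Fourier supports of the $\phi_BF_\theta$ have bounded overlap.
\end{proof}

A \emph{plank} of slope $\sigma\in[0,1]$, width $v$ and height $u$ is a set
\[\{t_0\le t\le t_0+u,\ b\le\pi_\sigma z\le b+v\}.\]
For an arc $\tau$ and a dyadic $u$, let $\bT_\tau(u)$ be the tiling of the plane by the \emph{tubes}
\[\{ju\le t<(j+1)u,\ \ k|\tau|u\le x-\sigma_\tau(t-ju)<(k+1)|\tau|u\},\qquad j,k\in\Z.\]
Let $T_\tau(z,u)$ be the one containing $z$. A plank of slope in $\overline\tau$, width $O(|\tau|u)$ and height $O(u)$ is covered by $O(1)$ of these tubes.

\begin{definition}
A measure $\mu$ is \emph{$R$-admissible} if $\mu(P)\le|P|^{1/2}$ for all planks with $1\le v\le u\le R$. Let $M_R(\mu)$ be the supremum of $\mu(Q)$ over axis-parallel squares $Q$ of side $R$. Let $D_A(R)$ be the least constant such that
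\[\int|F|^2d\mu\le D_A(R)\,M_R(\mu)^{1/3}\,\E(F)\]
for all $\psi$, all $(R,A)$-families and all $R$-admissible $\mu$.
\end{definition}

Unit squares have mass at most $\min(1,M_R(\mu))$, and $F$ has Fourier support of bounded diameter. Hence $D_A(R)\lesssim R$.

\subsection{Rescaling}
Let $|\tau|=\delta\ge R^{-1/2}$, and put
\[L_\tau(z)=(\delta\pi_{\sigma_\tau}z,\delta^2t),\qquad\psi_\tau(\xi)=\delta^{-2}\big(\psi(\xi_\tau+\delta\xi)-\psi(\xi_\tau)-\delta\sigma_\tau\xi\big).\]
Then $\Lambda^{-1}\le\psi_\tau''\le\Lambda$. After a common modulation, the functions $F_\theta\circ L_\tau^{-1}$, $\theta\subset\tau$, form a $(\delta^2R,A)$-family for $\psi_\tau$. Its sum $G$ satisfies
\begin{equation}\label{eq:resc}
|G\circ L_\tau|=|F_\tau|,\qquad\E(G)=\delta\,\E(F_\tau).
\end{equation}

\begin{lemma}\label{lem:resc}
Suppose that $\mu(P)\le\kappa|P|^{1/2}$ for all planks with slope in $\overline\tau$ and $\delta^{-1}\le v\le\delta u\le\delta R$. Then $\kappa^{-1}\delta^{3/2}(L_\tau)_*\mu$ is $\delta^2R$-admissible. If also $\mu(P)\le m$ for all planks of slope $\sigma_\tau$, width $\delta R$ and height $R$, then
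\[\int|F_\tau|^2d\mu\le D_A(\delta^2R)\,\kappa^{2/3}m^{1/3}\,\E(F_\tau).\]
\end{lemma}

\begin{proof}
The map $L_\tau$ has determinant $\delta^3$. It sends the first class of planks onto the planks in the definition of admissibility, and the second onto squares of side $\delta^2R$. By \eqref{eq:resc} the integral is at most
\[\kappa\delta^{-3/2}\cdot D_A(\delta^2R)(\kappa^{-1}\delta^{3/2}m)^{1/3}\cdot\delta\,\E(F_\tau).\qedhere\]
\end{proof}

\subsection{Refined decoupling}
For each $\theta$, take a partition of unity $\sum_{T\in\bT_\theta(R)}\phi_T=1$ by Schwartz functions adapted to $T$, with Fourier support in the dual box. The \emph{wave packets} are $F_T=\phi_TF_\theta$. Any set of them defines an $(R,A+1)$-family of energy $\lesssim\E(F)$. We use the refined decoupling theorem of Guth, Iosevich, Ou and Wang \cite[Theorem 4.2]{GIOW}, also found by Du and Zhang.

\begin{theorem}\label{thm:rd}
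For every $\e>0$ there is $\e'\in(0,\e)$ with the following property. Let $\bW$ be a set of tubes, and let $Y\subset[-R,2R]^2$ be a union of $R^{1/2}$-squares, each meeting at most $\ell$ of the dilates $R^{\e'}T$, $T\in\bW$. Then
\[\Big\|\sum_{T\in\bW}F_T\Big\|_{L^6(Y)}^6\lesssim_\e R^\e\ell^2\sum_{T\in\bW}\|F_T\|_6^6+R^{-1000}\E(F)^3.\]
\end{theorem}

The next consequence is due to Carbery, Iliopoulou and Wang \cite{CIW}.

\begin{lemma}\label{lem:ciw}
Let $\mu$ be $R$-admissible and supported in $[0,R)^2$. Let $\kappa\ge1$, and suppose that $\mu(R^{2\e'}T)\le\kappa$ for all $T\in\bW$. Then
\[\int\Big|\sum_{T\in\bW}F_T\Big|^2d\mu\lessapprox R^\e\kappa^{2/3}\E(F).\]
\end{lemma}

\begin{proof}
Packets whose dilates miss $[-R,2R]^2$, or with $\|F_T\|_2^2\le R^{-1000}\E(F)$, contribute a negligible amount. By pigeonholing we may assume $\|F_T\|_2^2\sim e_0$ for all $T\in\bW$. Then $|\bW|e_0\lesssim R\,\E(F)$, and $\|F_T\|_6^6\lesssim R^{-3}e_0^3$ by Bernstein's inequality.

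For dyadic $\ell\ge1$, let $Y_\ell$ be the union of the $R^{1/2}$-squares $q$ such that $3q$ meets $\sim\ell$ of the dilates $R^{\e'}T$. The sum is negligible on the other squares, and $\ell\mu(Y_\ell)\lesssim\kappa|\bW|$. Unit squares have mass at most $1$, so the integral of the sixth power against $\mu$ on $Y_\ell$ is controlled by its Lebesgue integral on $\bigcup3q$, up to a negligible error. H\"older's inequality and Theorem \ref{thm:rd} bound the contribution of $Y_\ell$ by
\[R^\e\,(\kappa|\bW|/\ell)^{2/3}\big(\ell^2|\bW|R^{-3}e_0^3\big)^{1/3}\lesssim R^\e\kappa^{2/3}\E(F).\qedhere\]
\end{proof}

\section{Incidence estimates}\label{sec:inc}

A nonempty $\delta$-separated set $X$ is a \emph{$(\delta,a,C)$-set} if $|X\cap B_r|\le Cr^a|X|$ for all balls of radius $r\ge\delta$. Given $Z\subset[0,2]^2$ and sets of slopes $H(z)\subset[0,1]$, let $\mathcal N_\delta(Z,H)$ be the $\delta$-covering number of the set of lines
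\[\{(\sigma,\pi_\sigma z):z\in Z,\ \sigma\in H(z)\}.\]
We quote two theorems. The first is the discretized Furstenberg set theorem of Ren and Wang \cite[Theorem 4.1]{RW}. The second is the planar two-ends inequality of Wang and Wu \cite[Theorem 2.1]{WW}, applied to the dual lines $\sigma\mapsto\pi_\sigma z$.

\begin{theorem}\label{thm:rw}
Let $0<a\le\min(d,2-d)$ and $\e>0$. There is $\eta_0>0$ such that the following holds for small $\delta$. If $Z$ is a $(\delta,d,\delta^{-\eta_0})$-set and each $H(z)$ is a $(\delta,a,\delta^{-\eta_0})$-set, then
\[\mathcal N_\delta(Z,H)\ge\delta^{-(3a+d)/2+\e}.\]
\end{theorem}

\begin{theorem}\label{thm:ww}
Let $a,C,\e>0$. If the $t$-coordinates of the points of $Z$ are $\delta$-separated and each $H(z)$ is a $(\delta,a,C)$-set with at least $\ell$ elements, then
\[\mathcal N_\delta(Z,H)\gtrsim_{a,C,\e}\delta^{1/2+\e}\ell^{3/2}|Z|.\]
\end{theorem}

\subsection{A Szemer\'edi--Trotter-type estimate}
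Let $1\le v\le u\le R$ be dyadic and $|\tau|=v/u$. We call $T\in\bT_\tau(u)$ \emph{$\rho$-heavy} if $\mu(T)>(uv/\rho)^{1/2}$.

\begin{lemma}\label{lem:st}
Let $\mu$ be a finite $R$-admissible measure and $1\le\rho\le R$. For fixed $u,v$, the sum of $\mu(T)$ over all $\rho$-heavy tubes is $\lessapprox\rho\,\mu(\R^2)$.
\end{lemma}

\begin{proof}
It suffices to bound $m|\bT|$, where $\bT$ is the set of these tubes with $\mu(T)\sim m$, and $m\gtrsim(uv/\rho)^{1/2}$. Pigeonholing gives $\ell\ge1$ and a set $Z$ of points lying in $\sim\ell$ tubes of $\bT$, with $m|\bT|\lessapprox\ell\mu(Z)$. We claim that
\begin{equation}\label{eq:st}
|\bT|\gtrapprox\ell^{3/2}(uv)^{-1/2}\mu(Z).
\end{equation}
The two inequalities give $m\lessapprox(uv/\ell)^{1/2}$. Hence $\ell\lessapprox\rho$, and the lemma follows.

To prove \eqref{eq:st}, fix $\e>0$. For $z\in Z$, let $H(z)$ be the set of arcs $\tau'$ of length $v/u$ with $T_{\tau'}(z,u)\in\bT$. Choose an arc $\tau(z)$ that maximizes
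\[|\tau|^{-\e}\,\#\{\tau'\in H(z):\tau'\subset\tau\}.\]
It contains $\gtrsim R^{-\e}\ell$ members of $H(z)$, and a subarc $\tau$ contains at most the fraction $(|\tau|/|\tau(z)|)^\e$ of these. At a logarithmic cost we may assume that $|\tau(z)|=\delta_1$ is constant. Partition $Z$ into sets $Z_S$ according to the tube $S=T_{\tau(z)}(z,u)$, and keep only the slopes in $\tau(z)$. Each tube of $\bT$ is then used by $O(1)$ of the sets $Z_S$, so we may treat one $S$ at a time.

Map $S$ affinely onto the unit square so that its arc of slopes becomes $[0,1)$. Put $\delta=v/(u\delta_1)$, and let $\nu$ be the image of $|S|^{-1/2}\mu|_{Z_S}$, with total mass $\|\nu\|$. Admissibility gives $\nu(B_r)\lesssim r$ for $r\ge\delta$. Therefore
\[\int_0^1(\nu\times\nu)\{|t-t'+\lambda(x-x')|\le\delta\}\,d\lambda\lesssim\iint\frac{\delta\,d\nu\,d\nu}{\delta+|z-z'|}\lessapprox\delta\|\nu\|.\]
By Cauchy--Schwarz, for some $\lambda\in[0,1]$ the image of $Z_S$ contains $\gtrapprox\|\nu\|/\delta$ points at which $t+\lambda x$ takes $\delta$-separated values. The shear $(x,t)\mapsto(x,t+\lambda x)$ acts on lines by $(\sigma,b)\mapsto(\sigma,b)/(1+\lambda\sigma)$, which is bi-Lipschitz. So Theorem \ref{thm:ww} applies with $a=\e$. It shows that $Z_S$ uses
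\[\gtrapprox R^{-3\e}\ell^{3/2}\delta^{-1/2}|S|^{-1/2}\mu(Z_S)\]
tubes. Since $\delta|S|=uv$ and $\e$ is arbitrary, this proves \eqref{eq:st}.
\end{proof}

\subsection{Exceptional directions}

\begin{lemma}\label{lem:peel}
Let $0<a\le\min(d,2-d)$ and $h>0$. For all sufficiently small $\eta>0$ the following holds when the dyadic number $\delta$ is small enough. Let $\nu$ be a measure on $[0,1)^2$ of mass at most $1$, with $\nu(Q)\le\delta^{-\eta}r^d$ for dyadic squares $Q$ of side $r\ge\delta$. Then each dyadic $\delta$-square $q$ can be given a set $\cC(q)$ of arcs of length at least $\delta$ such that:
\begin{enumerate}
\item[(i)] the squares with $\sum_{\tau\in\cC(q)}|\tau|^a>\delta^\eta$ have total mass at most $\delta^\eta$;
\item[(ii)] for every arc $\tau$ of length $\delta$ and every strip of slope $\sigma_\tau$ and width $\delta$, the squares $q$ that meet the strip, and for which $\tau$ lies in no member of $\cC(q)$, have total mass $\lesssim\delta^{(d+a)/2-h}$.
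\end{enumerate}
\end{lemma}

\begin{proof}
We build sets $H(q)$ of arcs of length $\delta$ greedily, starting from empty sets. Call an arc $\tau'$ of length at least $\delta$ \emph{full} for $q$ if it contains at least $(|\tau'|/\delta)^a$ members of $H(q)$.

Consider an arc $\tau$ of length $\delta$ and a strip $k\delta\le\pi_{\sigma_\tau}<(k+1)\delta$. Take the squares $q$ with centre in the strip for which $\tau$ lies in no full arc. If their total mass exceeds $\delta^{(d+a)/2-h}$, select the strip and add $\tau$ to $H(q)$ for each of these $q$. This makes $\tau$ full for them, so the process stops. Let $\cC(q)$ be the set of maximal full arcs at the end. Then (ii) holds.

Nothing is ever added inside a full arc. So each $\tau'$ contains at most $2(|\tau'|/\delta)^a$ members of $H(q)$. In particular $|H(q)|\le2\delta^{-a}$, and the number of selected strips is at most $2\delta^{-(3a+d)/2+h}$.

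Also $\sum_{\tau\in\cC(q)}|\tau|^a\le\delta^a|H(q)|$. If (i) fails, the squares with $|H(q)|>\delta^{\eta-a}$ have mass above $\delta^\eta$. Among them we find squares of comparable masses and total mass at least $\delta^{2\eta}$. Their centres form a $(\delta,d,O(\delta^{-3\eta}))$-set, and the slopes of each $H(q)$ form a $(\delta,a,O(\delta^{-\eta}))$-set. Theorem \ref{thm:rw} with $\e=h/2$ gives $\gtrsim\delta^{-(3a+d)/2+h/2}$ selected strips, provided $\eta\le\eta_0/4$. This is a contradiction.
\end{proof}

\section{A high-low decomposition for the projections}\label{sec:hl}

When $d=3/2$ we need to know more, namely that every heavy strip has its direction in a small set of arcs. The proof is a form of Falconer's exceptional set estimate \cite{Fa}, arranged as a high-low argument in the manner of \cite{GSW,GMW,FGM}.

\begin{lemma}\label{lem:hl}
Let $\delta_*\le1/2$ be dyadic, $J=\log_2(1/\delta_*)$, and let $\lambda$ be large. Let $\nu$ be a measure on $[0,1]^2$ of mass at most $1$, with $\nu(B_r)\le c_0r^{3/2}$ for $r\ge\delta_*$, where $c_0\ge1$. For $z\in[0,1]^2$ and dyadic $\delta$ with $\delta_*\le\delta\lesssim1/\lambda$, there are sets $\cC_\delta(z)$ of arcs of length $\delta$ such that:
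\begin{enumerate}
\item[(i)] if $\sigma\in[0,1)$ and $\nu\{z':|\pi_\sigma(z'-z)|\le\delta_*\}\ge C\lambda\delta_*$, then $\sigma$ lies in an arc of some $\cC_\delta(z)$;
\item[(ii)] if $\tau\in\cC_\delta(z)$, then $\nu\{z':|\pi_{\sigma_\tau}(z'-z)|\le\delta\}\lesssim\lambda\delta$;
\item[(iii)] $\int|\cC_\delta(z)|\,d\nu(z)\lesssim J^3c_0\lambda^{-1}\delta^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\chi$ with $\hat\chi$ supported in $[-1,1]$, $\chi(b)\sim(1+b^2)^{-5}$ and $|\chi'|\lesssim\chi$. A mollification of $(1+b^2)^{-5}$ will do. Put
\[g_\delta(\sigma,z)=\int\delta^{-1}\chi\big(\pi_\sigma(z-z')/\delta\big)\,d\nu(z'),\qquad\Delta_\delta=g_\delta-g_{2\delta}.\]
Then $g_\delta\lesssim\min(g_{2\delta},1/\delta)$ and $|\partial_\sigma g_\delta|\lesssim g_\delta/\delta$. Let $\cC_\delta(z)$ consist of the arcs of length $\delta$ that contain a slope $\sigma$ with
\[\Delta_\delta(\sigma,z)\ge\lambda/J\quad\text{and}\quad g_{2\delta}(\sigma,z)\le2\lambda.\]
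Property (ii) is immediate.

For (i), put $\lambda_\delta=\lambda(1+J^{-1}\log_2(1/\delta))$. The hypothesis gives $g_{\delta_*}\ge\lambda_{\delta_*}$, while $g_1<\lambda_1$. Take the largest $\delta$ with $g_\delta\ge\lambda_\delta$. Then $\delta\lesssim1/\lambda$ and $g_{2\delta}<\lambda_\delta-\lambda/J$, which proves (i).

For (iii), the derivative bound shows that each arc of $\cC_\delta(z)$ contains an interval of length $\gtrsim\delta/J$ on which $\Delta_\delta\ge\lambda/(2J)$ and $g_\delta\lesssim\lambda$. Thus
\[|\cC_\delta(z)|\lesssim\frac{J^3}{\delta\lambda^2}\int_0^1|\Delta_\delta(\sigma,z)|^2\,1_{\{g_\delta\lesssim\lambda\}}\,d\sigma.\]
For fixed $\sigma$, both $g_\delta$ and $\Delta_\delta$ are functions of $b=\pi_\sigma z$. The projection of $\nu$, restricted to $\{g_\delta\lesssim\lambda\}$, gives mass $\lesssim\lambda\delta$ to each $\delta$-interval. Since $\Delta_\delta$ has frequencies at most $1/\delta$, we obtain
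\[\int|\cC_\delta|\,d\nu\lesssim\frac{J^3}{\delta\lambda}\int_0^1\!\!\int|\hat\chi(\delta\xi)-\hat\chi(2\delta\xi)|^2|\hat\nu(\xi,-\sigma\xi)|^2\,d\xi\,d\sigma.\]
On $|\xi|\sim1/r$, with $\delta\le r\le1$, the squared multiplier is $\lesssim(\delta/r)^2$. The integral of $|\hat\nu(\xi,-\sigma\xi)|^2$ over this range is
\[\lesssim r\int_{|\zeta|\lesssim1/r}|\hat\nu(\zeta)|^2d\zeta\lesssim r^{-1}\sup\nu(B_r)\le c_0r^{1/2}.\]
The range $|\xi|\le1$ contributes $O(\delta^2)$. Summing over dyadic $r$ gives $O(c_0\delta^{1/2})$, and (iii) follows.
\end{proof}

\section{The weighted estimate}\label{sec:main}

We will prove the following form of Theorem \ref{thm:weighted}.

\begin{theorem}\label{thm:D}
For every $A$ we have $D_A(R)\lessapprox1$.
\end{theorem}

\begin{corollary}\label{cor:L3}
If $\mu$ is $R$-admissible, then $\int|F|^3d\mu\lessapprox\E(F)^{3/2}$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:local} with $r=R$, we may assume that $\mu$ lives on one square of side $R$, so its mass is at most $R$. Apply Theorem \ref{thm:D} to the restriction of $\mu$ to $\{|F|\ge\lambda\}$. This gives $\lambda^3\mu\{|F|\ge\lambda\}\lessapprox\E(F)^{3/2}$. By \eqref{eq:loc}, only $O(\log R)$ dyadic values of $\lambda$ matter.
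\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
Extend $\psi$ to $\R$ with the same bounds on $\psi''$. Split the frequencies into $O(1)$ intervals on which $\psi'\in[k,k+1)$, and replace $(\psi(\xi),x)$ by $(\psi(\xi)-k\xi,x-kt)$. A constant multiple of $\mu$ is then $R$-admissible. Multiply $E(f1_{\{\psi'\in\theta\}})$ by a band-limited Schwartz function of $t/R$. This gives a family of energy $\lesssim\|f\|_2^2$, and Corollary \ref{cor:L3} applies.
\end{proof}

Theorem \ref{thm:D} follows from a self-improving statement, whose proof occupies the next section.

\begin{proposition}\label{prop:ind}
Let $0<\gamma\le1$, and suppose that $D_A(R)\lessapprox R^\gamma$ for every $A$. Then there is $c=c(\gamma)>0$ such that $D_A(R)\lessapprox R^{\gamma-c}$ for every $A$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:D} assuming Proposition \ref{prop:ind}]
The set of $\gamma\ge0$ for which the hypothesis holds is closed and contains $1$. By the proposition its minimum is $0$.
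\end{proof}

\section{Proof of Proposition \ref{prop:ind}}\label{sec:proof}

Choose $h\le\gamma/100$ with $1/h$ an even integer. Choose $\eta<h$ so small that Lemma \ref{lem:peel} holds for all $a,d\in h\Z$ with $0<a\le d/3\le1/2$. Put
\[\zeta_j=(\eta/2)^{j+1},\qquad\zeta_*=\zeta_{3/h^2},\qquad\beta=\gamma\zeta_*/2.\]
We may assume that $R$ is large. By Lemma \ref{lem:local} we may assume that $\mu$ is supported in $[0,R)^2$, with total mass $M\le R$. By \eqref{eq:loc} we may assume $M\ge1$. Write $\E=\E(F)$. We will show that
\begin{equation}\label{eq:goal}
\int|F|^2d\mu\lessapprox R^{\gamma-\beta/3}M^{1/3}\E.
\end{equation}
Call a set \emph{small} if its measure is $\lessapprox R^{-\beta}M$. By the hypothesis of the proposition, a small set contributes an acceptable amount to \eqref{eq:goal}.

\subsection{Narrow part}
Call $z$ \emph{regular} if, for every dyadic $\rho\in[1,R]$, it lies in at most $R^\beta\rho$ tubes that are $\rho$-heavy, counting all dyadic $1\le v\le u\le R$. By Lemma \ref{lem:st} and Markov's inequality, the irregular points form a small set.

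\begin{lemma}\label{lem:narrow}
Let $\delta\in[R^{-1/2},1]$ be dyadic, let $Z'$ be a set of regular points, and let $(G_\theta)$ be an $(R,A')$-family. Suppose that each $z\in Z'$ is given a set $\cS(z)$ of at most $\ell$ arcs of length $\delta$. Suppose also that
\[\mu\{z\in Z'\cap P:\tau\in\cS(z)\}\le m\]
for every $\tau$ and every plank $P$ of slope $\sigma_\tau$, width $\delta R$ and height $R$. Then
\[\int_{Z'}\Big(\sum_{\tau\in\cS(z)}|G_\tau(z)|\Big)^2d\mu\lessapprox R^\beta(\delta^2R)^\gamma\,\ell^{2/3}m^{1/3}\,\E(G).\]
\end{lemma}

\begin{proof}
We may assume $1\le\ell\le R$. Say that $\tau$ is \emph{$\rho$-clean} at $z$ if no tube $T_{\tau'}(z,u)$ with $\tau'\subset\tau$ is $\rho$-heavy. By admissibility every arc is $1$-clean. For $\tau\in\cS(z)$, let $\rho(\tau,z)$ be the largest dyadic $\rho\le\ell$ for which $\tau$ is $\rho$-clean at $z$.

At most $2R^\beta\rho$ arcs of $\cS(z)$ have $\rho(\tau,z)=\rho$. This is trivial if $\rho>\ell/2$. Otherwise such arcs are not $2\rho$-clean, and it follows from regularity.

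Let $\mu_{\tau,\rho}$ be the restriction of $\mu$ to the $z\in Z'$ with $\tau\in\cS(z)$ and $\rho(\tau,z)=\rho$. By Cauchy--Schwarz, the integral in the lemma is
\[\lessapprox\sum_\rho R^\beta\rho\sum_\tau\int|G_\tau|^2d\mu_{\tau,\rho}.\]
A plank $P$ as in the first hypothesis of Lemma \ref{lem:resc} is covered by $O(1)$ tubes of comparable dimensions whose arc lies in $\tau$. Those that carry mass of $\mu_{\tau,\rho}$ are not $\rho$-heavy. Hence $\mu_{\tau,\rho}(P)\lesssim\rho^{-1/2}|P|^{1/2}$, and Lemma \ref{lem:resc} gives
\[\int|G_\tau|^2d\mu_{\tau,\rho}\lessapprox(\delta^2R)^\gamma\rho^{-1/3}m^{1/3}\E(G_\tau).\]
Now sum over $\tau$ and over $\rho\le\ell$.
\end{proof}

\subsection{The dimension of the measure}
Let $Q_\delta(z)$ be the dyadic square of side $\delta R$ containing $z$. Let $d_j(z)$ be the largest $d\in\{0,h,2h,\dots,3/2\}$ such that
\[\mu(Q_\delta(z))\le M\delta^d\quad\text{for all dyadic }\delta\in[R^{-1/2},R^{-\zeta_j}].\]
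This is nonincreasing in $j$. So there is a multiple $j\le2/h^2$ of $1/h$ with $d_j(z)=d_{j+1/h}(z)=:d$. It follows that
\begin{equation}\label{eq:frost}
\mu(Q_\delta(z))\le R^{2\zeta_{j+1/h}}M\delta^d\quad\text{for all dyadic }\delta\in[R^{-1/2},1].
\end{equation}
If $d<3/2$, there is also a dyadic $\delta_0\in[R^{-1/2},R^{-\zeta_j}]$ with
\begin{equation}\label{eq:tight}
M\delta_0^{d+h}<\mu(Q_{\delta_0}(z))\le M\delta_0^d.
\end{equation}
There are $O_h(\log R)$ possibilities for $(j,d,\delta_0)$. It therefore suffices to estimate the integral over the set $Z$ of regular points with given values of these parameters.

\subsection{The case $d<3/2$}
Let $\mathcal B$ be the set of squares $Q_{\delta_0}(z)$, $z\in Z$. Let $\nu$ be the restriction of $\mu/M$ to their union, dilated to the unit square. Put $I=\lfloor d/(3h)\rfloor$.

For $1\le i\le I$ and each dyadic $\delta\in[\delta_0,R^{-\zeta_{j+I-i}}]$, apply Lemma \ref{lem:peel} to $\nu$ with $a=ih$. Its hypothesis holds by \eqref{eq:frost}, since $2\zeta_{j+1/h}\le\eta\zeta_{j+I-i}$. For $B\in\mathcal B$, let $\cC_i(B)$ be the union over these $\delta$ of the sets $\cC(q)$, where $q$ is the $\delta$-square containing the dilate of $B$. By part (i) of the lemma, after discarding squares whose union is small we have
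\[\sum_{\tau\in\cC_i(B)}|\tau|^{ih}\lesssim R^{-2\zeta_{j+I-i+1}}.\]
So $\cC_i(B)$ contains at most $\delta^{-ih}$ arcs of length $\delta$, and all its arcs satisfy
\begin{equation}\label{eq:size}
\delta_0\le|\tau|\le R^{-\zeta_{j+I-i+1}}\le R^{-\zeta_*}.
\end{equation}
Let $\cS(B)$ be the set of maximal arcs in $\bigcup_i\cC_i(B)$, which is empty if $I=0$. On $B$ we write
\[F=\sum_{\tau\in\cS(B)}F_\tau+F^B,\]
where $F^B$ is the sum of the $F_\theta$ with $\theta$ outside $\bigcup\cS(B)$.

\emph{The arcs.} The \emph{level} of $\tau\in\cS(B)$ is the least $i$ with $\tau\in\cC_i(B)$. Consider the arcs of level $i$ and length $\delta$. There are at most $\ell=\delta^{-ih}$ of them for each $B$. If $i=1$, we apply Lemma \ref{lem:narrow} with $m=M$.

If $i\ge2$, then by maximality such an arc lies in no member of $\cC_{i-1}(B)$. By \eqref{eq:size}, $\delta$ is one of the scales used to define $\cC_{i-1}$. So Lemma \ref{lem:peel}(ii) allows us to take $m\lesssim M\delta^{(d+(i-1)h)/2-h}$. Since $ih\le d/3$,
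\[\ell^{2/3}m^{1/3}\lesssim M^{1/3}\delta^{d/6-ih/2-h/2}\le M^{1/3}\delta^{-h}.\]
The last bound also holds for $i=1$. By Lemma \ref{lem:narrow} and \eqref{eq:size}, these arcs contribute
\[\lessapprox R^{\gamma+\beta}\delta^{2\gamma-h}M^{1/3}\E\le R^{\gamma-\beta}M^{1/3}\E.\]
There are $O_h(\log R)$ pairs $(i,\delta)$.

\emph{The remainder.} By Lemma \ref{lem:local}, the hypothesis of the proposition and \eqref{eq:tight},
\begin{equation}\label{eq:ball}
\sum_B\int_B|F^B|^2d\mu\lessapprox(\delta_0R)^{\gamma-1}(M\delta_0^d)^{1/3}\sum_\theta\sum_{B\in\mathcal B_\theta}\|\phi_BF_\theta\|_2^2.
\end{equation}
Here $\mathcal B_\theta$ is the set of retained squares $B$ for which $\theta$ lies outside $\bigcup\cS(B)$.

A strip of slope $\sigma_\theta$ and width $\delta_0R$ meets $\lesssim\delta_0^{-d/3-3h}$ squares of $\mathcal B_\theta$. To see this when $I\ge1$, apply Lemma \ref{lem:peel}(ii) with $a=Ih>d/3-h$ to the arc of length $\delta_0$ containing $\theta$. The squares have total mass $\lesssim M\delta_0^{(d+Ih)/2-h}$, and each has mass above $M\delta_0^{d+h}$. When $I=0$ we have $d<3h$, and the bound $|\mathcal B|\le\delta_0^{-d-h}$ is enough.

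Let $z_B$ be the centre of $B$. Since $\delta_0R\ge R^{1/2}$,
\[W_\theta*|\phi_B|^2(z)\lesssim\delta_0\big(1+|\pi_{\sigma_\theta}(z-z_B)|/(\delta_0R)\big)^{-10}.\]
Hence \eqref{eq:loc} gives
\[\sum_{B\in\mathcal B_\theta}\|\phi_BF_\theta\|_2^2\lesssim\delta_0^{1-d/3-3h}\|F_\theta\|_2^2.\]
So \eqref{eq:ball} is $\lessapprox R^\gamma\delta_0^{\gamma-3h}M^{1/3}\E\le R^{\gamma-\beta}M^{1/3}\E$. This proves \eqref{eq:goal} on $Z$.

\subsection{The case $d=3/2$}
Let $\nu$ be $\mu|_Z/M$, dilated to the unit square. Take $\e'$ from Theorem \ref{thm:rd} with $\e=h$. Put $\lambda=R^h$, and let $\delta_*$ be the least dyadic number that is at least $R^{-1/2+2\e'}$. By \eqref{eq:frost}, Lemma \ref{lem:hl} applies with $c_0=R^{h/4}$. We write $\cC_\delta(z)$ for $\cC_\delta(z/R)$.

Split $F=F'+F''$, where $F''$ is the sum of the wave packets with
\[\mu(Z\cap R^{2\e'}T)\ge C\lambda\delta_*M\]
and $C$ is the constant of Lemma \ref{lem:hl}(i). Since $1\le M\le R$, Lemma \ref{lem:ciw} gives
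\[\int_Z|F'|^2d\mu\lessapprox R^h\big(1+MR^{-1/2+3h}\big)^{2/3}\E\lesssim R^{3h}M^{1/3}\E,\]
which is acceptable.

By Lemma \ref{lem:hl}(iii), outside a subset of $Z$ of measure $\lessapprox c_0\lambda^{-1/2}M=R^{-h/4}M$ we have $|\cC_\delta(z)|\le(\lambda\delta)^{-1/2}$ for every $\delta$. This subset is small, and we discard it. Let $\cS(z)$ be the set of maximal arcs in $\bigcup_\delta\cC_\delta(z)$.

If $F_T$ is a packet of $F''$ and $z\in R^{2\e'}T$, then Lemma \ref{lem:hl}(i) places its arc $\theta$ inside a member of $\cS(z)$. The other packets of $F''$ are negligible at $z$. Therefore
\[|F''(z)|\le\sum_{\tau\in\cS(z)}|F''_\tau(z)|+O(R^{-100}\E^{1/2}).\]
For the arcs of length $\delta$, apply Lemma \ref{lem:narrow} with $\ell=(\lambda\delta)^{-1/2}$. By Lemma \ref{lem:hl}(ii) we may take $m\lesssim\lambda\delta M$, so that $\ell^{2/3}m^{1/3}\lesssim M^{1/3}$. As $\delta\lesssim R^{-h}$, these arcs contribute
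\[\lessapprox R^{\gamma+\beta-2\gamma h}M^{1/3}\E\le R^{\gamma-\beta}M^{1/3}\E.\]
This proves \eqref{eq:goal}, and so Proposition \ref{prop:ind} holds with $c=\beta/3$.\qed

\section{Maximal estimates}\label{sec:max}

\subsection{Broad-narrow decomposition}
A maximal function is an integral against the image of $dx$ under a map $x\mapsto(x,t(x))$. Such a measure satisfies
\begin{equation}\label{eq:kt}
\mu(Q)\le u\quad\text{for all axis-parallel squares $Q$ of side }u\in[1,R],
\end{equation}
but it need not be admissible. We bridge the gap by the broad-narrow method of Bourgain and Guth \cite{BG}. For a tube $S=\{0\le t<R,\ b_S\le\pi_{\sigma_\tau}z<b_S+|\tau|R\}$ of $\bT_\tau(R)$, put
\[\E(\tau,S)=R^{-1}\sum_{\theta\subset\tau}\int|F_\theta|^2\Big(1+\frac{|\pi_{\sigma_\tau}z-b_S|}{|\tau|R}+\frac{|t|}R\Big)^{-100}dz.\]

\begin{proposition}\label{prop:bn}
Let $\mu$ be supported in $\R\times[0,R)$ and satisfy \eqref{eq:kt}. For every dyadic $\delta_1\in[R^{-1/2},1]$,
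\[\int|F|^3d\mu\lessapprox\sum_{|\tau|>\delta_1}|\tau|^{-1/2}\sum_S\E(\tau,S)^{3/2}+\sum_{|\tau|=\delta_1}\int|F_\tau|^3d\mu.\]
\end{proposition}

\begin{proof}
Let $K\le R^{1/2}$ be dyadic. Fix dyadic $1\le v\le u\le R$ and a dyadic square $Q$ of side $u$. Select tubes $T_1,T_2,\dots$ of width $v$ and height $u$ as long as each new one contains more than $(uv)^{1/2}$ of the mass in $Q$ not yet covered. By \eqref{eq:kt}, at most $(u/v)^{1/2}$ tubes are selected. If $z\in Q$ is first covered by $T_k$, call the slope of $T_k$ \emph{bad} for $z$. Doing this for all $v,u,Q$ gives each point $O(\log^2R)$ bad slopes.

For $|\tau|=1/K$, let $\mu_\tau$ be the restriction of $\mu$ to the points with no bad slope within $1/K$ of $\tau$. Let $P$ be a plank with slope in $\overline\tau$ and dimensions comparable to $v,u$. It meets $O(1)$ squares $Q$, and its uncovered points have mass $\lesssim(uv)^{1/2}$. A tube $T_k$ whose slope is at least $1/K$ from $\tau$ meets $P\cap Q$ in a set of diameter $O(Kv)$, hence of mass $O(Kv)$. Thus $\mu_\tau(P)\lesssim K|P|^{1/2}$.

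Lemma \ref{lem:resc}, \eqref{eq:resc} and Corollary \ref{cor:L3} now give $\int|F_\tau|^3d\mu_\tau\lessapprox K\E(F_\tau)^{3/2}$. We apply this to $\phi_SF$ on each square $S\in\bT_{[0,1)}(R)$ in the strip. At each point, only $O(\log^2R)$ of the $K$ arcs are near a bad slope. So
\begin{equation}\label{eq:step}
\int|F|^3d\mu\lesssim_\e(\log 2R)^4\sum_{|\tau|=1/K}\int|F_\tau|^3d\mu+K^3R^\e\sum_S\E([0,1),S)^{3/2}.
\end{equation}

For $|\tau|=\delta$, the measure $\delta^2(L_\tau)_*\mu$ satisfies \eqref{eq:kt} at scale $\delta^2R$, up to a constant. So \eqref{eq:step} applies to $F_\tau$ after rescaling. By \eqref{eq:resc}, its last sum becomes $\delta^{-2}\sum_S(\delta\,\E(\tau,S))^{3/2}$. Iterate with $K\sim R^\e$, shortening the last step so as to end at $\delta_1$. There are $O(1/\e)$ steps, and the proposition follows.
\end{proof}

\subsection{The circle}

\begin{proof}[Proof of Theorem \ref{thm:max}]
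Let $\|c\|_2=1$. Enlarge $R$ to a power of $4$, with all times now in $[0,R)$. Replace $x$ by $x/N$, so that the sum has period $N$. Choose a measurable $N$-periodic $t(x)$ at which the supremum is nearly attained, and let $\mu$ be the image of $dx|_{[0,R)}$ under $x\mapsto(x,t(x))$.

As in the proof of Theorem \ref{thm:weighted}, a splitting and a shear reduce us to $\psi'\in[0,1)$. The shear affects \eqref{eq:kt} only by a constant. Let $c_\tau$ be the restriction of $c$ to the $n$ with $\psi'(n/N)\in\tau$. Let $F_\theta$ be the sum with coefficients $c_\theta$, multiplied by $\phi_Q$, where $Q$ is a square of side $O(R)$ containing the support of $\mu$. It suffices to prove
\[\int|F|^3d\mu\lessapprox R\,(N^{3/4}+R^{1/2}).\]

Apply Proposition \ref{prop:bn} with $\delta_1\sim N^{-1/2}$. Let $|\tau|=\delta$. A tube $S$ meets $O(1+\delta R/N)$ periods at each time, so Parseval's identity on each period gives
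\[\E(\tau,S)\lesssim(N+\delta R)\|c_\tau\|_2^2,\qquad\sum_S\E(\tau,S)\lesssim R\|c_\tau\|_2^2.\]
Hence the arcs of length $\delta>\delta_1$ contribute
\[\lesssim R\,(N/\delta+R)^{1/2}\lesssim R\,(N^{3/4}+R^{1/2}).\]
For $|\tau|=\delta_1$ the sum has $O(N^{1/2})$ terms, so $|F_\tau|\lesssim N^{1/4}\|c_\tau\|_2$. These arcs contribute $O(RN^{3/4})$.
\end{proof}

\begin{proof}[Proof of convergence in Theorem \ref{thm:conv}]
Let $u_N$ be the part of $u$ with $N\le|n|<2N$, for large dyadic $N$. Apply Theorem \ref{thm:max} with $R=N^\alpha$ and $\psi(\xi)=\pm N^{-\alpha}\varphi(\pm N\xi)$, using conjugation and reflection to fix the signs. For $s>\max(1/4,\alpha/6)$ we obtain
\[\sum_N\Big\|\sup_{0\le t\le1}|u_N|\Big\|_{L^3(\T)}\lesssim\|f\|_{H^s}.\]
So for almost every $x$ the series $\sum_Nu_N(x,t)$ converges uniformly in $t\in[0,1]$. Thus $u(x,\cdot)$ is continuous, and $u(x,0)=f(x)$ almost everywhere.
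\end{proof}

\subsection{The line}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Let $Ug(x,t)=\int\hat g(\xi)e(x\xi-t\xi^2/2)\,d\xi$. We first show that
\begin{equation}\label{eq:line}
\Big\|\sup_{0\le t<R}|Ug|\Big\|_3\lessapprox R^{1/6}\|g\|_3\qquad\text{if }\operatorname{supp}\hat g\subset[-1,1].
\end{equation}
By the Riesz projection and reflection we may assume that $\hat g$ is supported in $[0,1]$. Let $\widehat{g_\theta}=\hat g1_\theta$, and let $F_\theta$ be $Ug_\theta$ times a band-limited Schwartz function of $t/R$. Let $\mu$ be the image of $dx$ under a linearizing map $x\mapsto(x,t(x))$.

Apply Proposition \ref{prop:bn} with $\delta_1=R^{-1/2}$. Since $\mu(S)\lesssim R$, the locally constant property gives $\int|F_\theta|^3d\mu\lesssim R^{1/4}\sum_S\E(\theta,S)^{3/2}$. So the last term of the proposition has the same form as the others.

Let $|\tau|=\delta$ and $w_S(x)=(1+|x-b_S|/(\delta R))^{-10}$. Insert a smooth cutoff to a neighbourhood of $\theta$ and integrate by parts in the kernel of $U$. This gives $\E(\tau,S)\lesssim\int\sum_{\theta\subset\tau}|g_\theta|^2w_S$. By H\"older's inequality,
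\[\delta^{-1/2}\sum_{|\tau|=\delta}\sum_S\E(\tau,S)^{3/2}\lesssim R^{1/2}\int\Big(\sum_\theta|g_\theta|^2\Big)^{3/2}\lesssim R^{1/2}\|g\|_3^3.\]
The last step is Rubio de Francia's inequality \cite{RdF}, which bounds the square function over disjoint intervals on $L^p$ for $2\le p<\infty$. This proves \eqref{eq:line}.

With a smooth frequency cutoff, the kernel of $U$ has $L^1$ norm $O(R^{1/2})$ for $t\le R$. Interpolation with the resulting $L^\infty$ bound gives the constant $R^{1/2-1/p+\e}$ on $L^p$ for $p\ge3$. A Littlewood--Paley piece of $f$ at frequency $N$ corresponds to $R\sim N^2$, so it costs $N^{1-2/p+2\e}$. Summing over $N$ proves the theorem.
\end{proof}

\subsection{Examples}\label{sec:ex}
We first prove the negative half of Theorem \ref{thm:conv}, using the example of \cite{DK}. Let $N$ be large and dyadic, so that $|\varphi'(N)|\sim N^{\alpha-1}$. For a small constant $c$, let
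\[f_N(x)=\sum_{N\le n\le N+cN^{1/2}}e(nx).\]
In this range $\varphi(n)=\varphi(N)+\varphi'(N)(n-N)+O(c^2N^{\alpha-1})$. Every $x\in\T$ is within $1/N$ of $\varphi'(N)t$ modulo $1$ for one of the times
\[t=\frac{k}{N|\varphi'(N)|}\lesssim N^{1-\alpha},\qquad1\le k\le N.\]
At that time the solution has size $\gtrsim N^{1/2}$, while $\|f_N\|_{H^s}\sim N^{s+1/4}$.

These times, taken over all $N$, form a sequence tending to $0$. Suppose that convergence held for every $f\in H^s$, with $s\ge0$. By Banach's principle, the maximal operator along this sequence would be continuous in measure on $H^s$. The functions $N^{-1/2}f_N$ contradict this when $s<1/4$. The same example shows that the term $N^{1/4}$ in Theorem \ref{thm:max} is needed whenever $\psi'\sim1$.

For the term $R^{1/6}$ we adapt an example of Fu, Ren and Wang. Let $N^{3/2}\le R\le N^2$. By \cite[Theorem 1.4 and Corollary 4.2]{FRW}, there is $\psi_0\in C^2([1,2])$ with $\psi_0',\psi_0''\sim1$ such that $\psi_0(n/N)\in(N/R)\Z$ for a set $X$ of $\gtrsim R^{1/3}$ integers $n\in[N,2N]$. Take $\psi(\xi)=\psi_0(\xi)+N\xi/R$ and $c=1_X$. At the points $(x,t)=(k/N,kR/N)$, $1\le k\le N$, every phase $nx-\psi(n/N)t$ with $n\in X$ is an integer. So the maximal function is $\gtrsim|X|\gtrsim R^{1/6}\|c\|_2$ on a set of measure $\gtrsim1$. To reach the threshold $1/4$ for $\alpha>3/2$, one therefore has to use more about $\varphi$ than the size of its second derivative.

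\end{document}
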